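# Canonical Forms of the Gauss–Manin Connection for Hypergeometric Integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study integrals of products of powers of arbitrary polynomials, with exponents $a_j+b_j\varepsilon$. The class contains the integrals of hypersphere arrangements and dimensionally regularized Feynman integrals. We show that the Gauss–Manin connection is polynomial in $\varepsilon$ in a suitable rational basis, with degrees governed by a Hodge filtration. Near any point of the compactified parameter space it can be transformed into $\varepsilon$ times a logarithmic $1$-form. It can be transformed algebraically into $\varepsilon\sum A_\nu\,d\log h_\nu$, with constant $A_\nu$, if and only if its solutions are polylogarithmic. This proves the existence of the canonical differential equations conjectured by Henn.

## 1. Introduction

Let $S$ be a smooth irreducible affine variety over $\mathbf C$, with coordinate ring $\mathcal O$ and function field $K$. Let $f_1,\dots,f_m\in\mathcal O[x_1,\dots,x_n]$ be nonzero, and let $X\subset S\times\mathbf C^n$ be the complement of $f_1\cdots f_m=0$. We consider
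$$
\mathcal J(\varphi)=\int_{\mathfrak z}\Phi\,\varphi,\qquad \Phi=\prod_{j=1}^m f_j^{\,a_j+b_j\varepsilon}\qquad(a_j\in\mathbf Q,\ b_j\in\mathbf Z).\tag{1}
$$
Here $\varphi$ is a regular $n$-form along the fibres of $X\to S$, and $\mathfrak z$ is a twisted cycle with coefficients meromorphic in $\varepsilon$. The hypersurfaces may be singular and in any position, and some $b_j$ may vanish.

Write $\Omega^\bullet$ for the regular forms on the generic fibre, with scalars extended to $K(\varepsilon)$, and put $\nabla=d+d\log\Phi\wedge$. The twisted cohomology
$$
\mathcal H=\Omega^n/\nabla\Omega^{n-1}
$$
has finite dimension $r$ over $K(\varepsilon)$ and carries the Gauss–Manin connection $\nabla_S$ (see [2]). For a basis $e=(e_1,\dots,e_r)$ we write $\nabla_Se=e\,\Theta$, so that $d\mathcal J(e)=\mathcal J(e)\,\Theta$.

A *solution* is a $K(\varepsilon)$-linear map $\mathcal J:\mathcal H\to\mathcal M((\varepsilon))$ commuting with differentiation, where $\mathcal M$ is the field of meromorphic functions on a small ball in $S$. The Laurent expansions of the integrals (1) are solutions. By twisted de Rham duality they span all solutions over $\mathbf C((\varepsilon))$.

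For hyperplanes in general position, logarithmic forms give a basis in which $\Theta$ is linear in the exponents and has logarithmic poles [2]. For hyperspheres these forms no longer suffice. Aomoto and Machida [3] described $\Theta$ recursively by Cayley–Menger determinants, again in general position. Their formulas have poles in the exponents, and they asked whether the $1$-forms occurring in them are logarithmic. The general problem is to determine how much of the hyperplane normal form survives for arbitrary $f_j$.

**Definition 1.** A basis $u$, obtained from a basis of $\mathcal H$ by a matrix *rational in $\varepsilon$*, is in *$\varepsilon$-form* if
$$
\nabla_Su=\varepsilon\,uA\tag{2}
$$
with $A$ independent of $\varepsilon$. It is in *$d\log$ form* if moreover the matrix is algebraic in the parameters and $A=\sum_\nu A_\nu\,d\log h_\nu$, with constant matrices $A_\nu$ and algebraic functions $h_\nu$.

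Feynman integrals in dimension $4-2\varepsilon$ have the shape (1) in the Baikov representation ([4], [25]). Henn [22] conjectured that their differential equations can be brought to the canonical form (2), and this has become a standard way of computing them. Its general existence has remained open, even for polylogarithmic integrals (see [7], [16]). We prove it for all integrals (1).

Fix $\ell\ge1$ with all $\ell a_j\in\mathbf Z$. Let $Y\to X$ be the étale $\mu_\ell$-covering $y^\ell=\prod f_j^{\ell a_j}$, and put $g=\prod f_j^{b_j}$. Then $\Phi=y\,g^\varepsilon$. We assume:

**(H)** There is a smooth projective $\mu_\ell$-equivariant family $\overline Y\to S$ in which $Y$ is the complement of a relative simple normal crossing divisor $D$.

By equivariant resolution of singularities and generic smoothness, (H) always holds after shrinking $S$.

In §2 we collect the facts needed from Hodge theory, and in §3 we state Theorems 1–4. The Hodge filtration of $\mathcal H$ is constructed in §4. Theorems 1 and 2 are proved in §5, and Theorems 3 and 4 in §6. In §7 we return to hyperspheres (Theorem 5) and work out an elliptic example.

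## 2. Basic Facts

A *variation* means an admissible, graded-polarizable variation of mixed $\mathbf Q$-Hodge structure on a smooth variety. We identify it with the underlying algebraic bundle with regular singular connection. It is *Hodge–Tate* if only types $(p,p)$ occur. We use the following known results.

**(B1)** ([14], [23], [28], [29]) Variations form an abelian tensor category, and morphisms are strict for $F$ and $W$. The monodromy of each $\operatorname{Gr}^W_q$ is semisimple. The monodromy invariants form a constant subvariation. A subvariation over a dense Zariski open set extends to the whole base.

**(B2)** (Deligne; see [11, (2.13)]) A mixed Hodge structure has a functorial splitting $\bigoplus I^{a,b}$ with
$$
F^p=\bigoplus_{a\ge p}I^{a,b},\qquad W_q=\bigoplus_{a+b\le q}I^{a,b},\qquad \overline{I^{a,b}}\subset I^{b,a}\oplus\bigoplus_{a'<a,\ b'<b}I^{b',a'} .
$$
We put $\Lambda_p=\bigoplus_{a\le p}I^{a,b}$. It is a complement of $F^{p+1}$.

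**(B3)** ([23], [29]) Local monodromy is quasi-unipotent. Suppose it is unipotent along a normal crossing boundary. Then $F$ extends to subbundles of Deligne's canonical extension, with $\operatorname{Gr}_F\operatorname{Gr}^W$ locally free. Given local coordinates, the fibre at a boundary point carries a functorial limit mixed Hodge structure with this $F$, for which the residues have type $(-1,-1)$. A residue which vanishes on $\operatorname{Gr}^W$ maps $W_q$ into $W_{q-2}$.

**(B4)** ([28, 2.14, 3.11, 3.27]) Let $L$ be a variation on $Y$, with unipotent monodromy along $D$ and canonical extension $\overline L$. Its cohomology along the fibres is a variation on $S$, functorially in $L$. The underlying bundle with connection is the hypercohomology of $\Omega^\bullet_{\overline Y/S}(\log D)\otimes\overline L$. The subbundle $F^p$ is the image of the hypercohomology of the subcomplex with terms $\Omega^i_{\overline Y/S}(\log D)\otimes F^{p-i}\overline L$.

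**(B5)** ([20]) Let $Z$ be smooth and connected, and let $\mathfrak a\subset\mathbf Q\pi_1(Z,z)$ be the augmentation ideal. The algebras $\mathbf Q\pi_1(Z,z)/\mathfrak a^k$ form a variation $\Pi_k$. The powers of $\mathfrak a$ are subvariations, and $\mathfrak a/\mathfrak a^2=H_1(Z,\mathbf Q)$ has its usual mixed Hodge structure. If $\mathfrak a^k$ kills a variation $V$, the action $\Pi_k\otimes V\to V$ is a morphism.

**Lemma 2.** *In a mixed Hodge structure, $\Lambda_p$ is the complex conjugate of $C_p=\sum_qF^{q-p}\cap W_q$.*

*Proof.* The first two formulas of (B2) give $C_p=\bigoplus_{b\le p}I^{a,b}$. By the third, its conjugate lies in $\Lambda_p$. The dimensions agree. ∎

By a *$d\log$ integral* on $Z$ we mean a homotopy invariant $\mathbf C$-linear combination of iterated integrals of forms $d\log h$, with $h\in\mathcal O(Z)^\times$. Constants are included.

**Lemma 3.** *A $d\log$ integral $I$ of length at most $k$ kills $\mathfrak a^{k+1}$. Suppose that $I:\pi_1(Z)\to\mathbf C$ is a homomorphism, and that it vanishes on the loops around the boundary divisors of a smooth compactification. Then $I=0$.*

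*Proof.* Write $I$ in terms of forms $\omega_i=d\log h_i$, with the $h_i$ multiplicatively independent modulo constants. Their divisors on the compactification are linearly independent. Hence so are the classes of the $\omega_i$ in $H^1(Z,\mathbf C)$.

Let $c_{i_1\dots i_k}$ be the coefficients of length $k$. By [12], $I$ kills $\mathfrak a^{k+1}$ and
$$
I\big((\gamma_1-1)\cdots(\gamma_k-1)\big)=\sum c_{i_1\dots i_k}\int_{\gamma_1}\omega_{i_1}\cdots\int_{\gamma_k}\omega_{i_k}.
$$
A homomorphism kills $1$ and $\mathfrak a^2$. Descending induction on $k$ therefore gives $I=\int\sum c_i\omega_i$. The last hypothesis says that $\sum c_i\operatorname{div}h_i=0$, so all $c_i$ vanish. ∎

## 3. Main Theorems

**Theorem 1.** *There are a basis $e_1,\dots,e_r$ of $\mathcal H$ over $K(\varepsilon)$ and integers $0\le k_i\le n$ such that each $\Theta_{ij}$ is a polynomial in $\varepsilon$ with*
$$
\deg_\varepsilon\Theta_{ij}\le k_i-k_j+1 .\tag{3}
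$$
*A negative bound means $\Theta_{ij}=0$. The basis can be chosen so that $\Theta$ is regular at any prescribed point $s_0\in S$.*

Let $\Psi=\sum_{k\ge0}\varepsilon^k\Psi_k$ be the solution of $d\Psi=\Psi\Theta$ with $\Psi(s_0)=1$.

**Theorem 2.** *Let $o$ be any point of a smooth compactification of $S$ with normal crossing boundary, given near $o$ by $t_1\cdots t_\nu=0$ $(\nu\ge0)$. After replacing $t_1,\dots,t_\nu$ by suitable roots, there is a basis $u=eT$ near $o$ such that*
$$
\nabla_Su=\varepsilon\,u\Big(\sum_{i=1}^\nu A_i\frac{dt_i}{t_i}+dB\Big),
$$
*where the $A_i$ are constant, $B$ is holomorphic at $o$, and both are independent of $\varepsilon$.*

*The entries of $T$ are polynomials of degree at most $n$ in $\varepsilon$, and $\det T$ is a nonzero monomial in $\varepsilon$. Their coefficients are meromorphic at $o$, and lie in the field generated over $K$ by the entries of $\Psi_0,\dots,\Psi_{n+1}$.*

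The next theorem decides when the basis can be made algebraic and global, with $d\log$ coefficients.

**Definition 4.** A germ of a function on $S$ is *polylogarithmic* if, on some connected variety $Z$ étale over $S$, it is a branch of a finite sum $\sum c_\alpha I_\alpha$, with $c_\alpha\in\mathcal O(Z)$ and $d\log$ integrals $I_\alpha$.

In §4 we construct an $\mathcal O[\varepsilon]$-lattice $M\subset\mathcal H$, locally spanned by the $e_i$. Each quotient $M_N=M/\varepsilon^NM$ carries a flat weight filtration $W$.

**Theorem 3.** *The following are equivalent.*

1. *The Laurent coefficients of $\mathcal J(\varphi)$ are polylogarithmic, for all solutions $\mathcal J$ and all $\varphi\in\mathcal H$.*
2. *$\mathcal H$ has a basis in $d\log$ form.*
3. *The monodromy of $W_qM_{n+2}/W_{q-2}M_{n+2}$ is finite for every $q$.*

*In this case there is a finite étale covering $S'\to S$ such that the $h_\nu$ can be taken in $\mathcal O(S')^\times$, and $u$ can be taken to be a basis of the pullback of $M[\varepsilon^{-1}]$ over $\mathcal O(S')[\varepsilon^{\pm1}]$.*

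In applications one often knows the integrals over a single cycle only. This is enough.

**Theorem 4.** *Fix one solution $\mathcal J$. Suppose that the Laurent coefficients of all $\mathcal J(\varphi)$ are polynomials, with algebraic functions as coefficients, in logarithms and multiple polylogarithms of algebraic arguments. Then $\mathcal J$ factors through a quotient connection of $\mathcal H$ which has a basis $u$ in $d\log$ form. Thus*
$$
d\mathcal J(u)=\varepsilon\,\mathcal J(u)\sum_\nu A_\nu\,d\log h_\nu ,
$$
*and every $\mathcal J(\varphi)$ is a linear combination of the $\mathcal J(u_i)$, with coefficients algebraic in the parameters and rational in $\varepsilon$.*

**Remark.** For a given system in one variable, Lee and Pomeransky [24] give a test for reducibility to $\varepsilon$-form. Forms (2) have been constructed for many elliptic and Calabi–Yau families ([1], [16], [19], [26]).

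The closest earlier work is that of Bree et al. [7], [8]. In the basis $\varepsilon^{k_i}e_i$, condition (3) is what they call an $F^\bullet$-compatible equation. They proved that such an equation can be $\varepsilon$-factorized, and conjectured from examples that their reduction algorithm always produces one on the maximal cut. Theorem 1 shows that an $F^\bullet$-compatible basis always exists, with or without cuts. We make no claim about that particular algorithm. The simple poles of Theorem 2 are those hoped for in [16].

**Remark.** Two ideas are borrowed. First, the truncations of $g^\varepsilon$ form the logarithm variation of [6]. It has been used to put Hodge structures on Alexander modules [17], and the Laurent coefficients of Lauricella integrals are treated motivically in [10]. Second, normalizing a connection by a filtration opposite to $F$ is the method of [27] and [15]; see also [5].

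The functions of Definition 4 are more general than multiple polylogarithms (see [9]). For this reason Theorem 4 needs a separate argument.

## 4. Hodge Filtration of the Twisted Cohomology

We give $\varepsilon$ the Hodge type $(-1,-1)$. Each step of the Hodge filtration then involves only finitely many powers of $\varepsilon$. This will allow us to deduce exact identities from identities modulo $\varepsilon^{n+2}$.

**Definition 5.** An *$\varepsilon$-variation* is a finitely generated $\mathcal O[\varepsilon]$-module $P$ with an integrable $\mathbf C[\varepsilon]$-linear connection, an exhaustive decreasing filtration $F$ by $\mathcal O$-submodules satisfying $\varepsilon F^p\subset F^{p-1}$, and a structure of variation on each $P_N=P/\varepsilon^NP$, such that:

- (E1) $F^pP_N$ is the image of $F^pP$;
- (E2) the projection $P_{N+1}\to P_N$ and the map $\varepsilon:P_N(1)\to P_{N+1}$ are morphisms;
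- (E3) $F^0P_1=P_1$ and $F^{n+1}P_1=0$.

Since $g$ is a unit on $Y$, we have a complex
$$
E^\bullet=\big(\Omega^\bullet_{\overline Y/S}(\log D)[\varepsilon],\ d+\varepsilon\,d\log g\wedge\big).
$$
Let $F^pE^i$ consist of the forms of degree at most $i-p$ in $\varepsilon$. These are subcomplexes. Put $H^q=\mathbb H^q(\overline Y,E^\bullet)$ and $H=H^n$. They are finitely generated over $\mathcal O[\varepsilon]$ and carry the Gauss–Manin connection. Let $F^pH$ be the image of $\mathbb H^n(F^pE^\bullet)$. This filtration is exhaustive, because cohomology commutes with direct limits.

**Lemma 6.** *$H$ is an $\varepsilon$-variation.*

*Proof.* Consider $L_N=\mathcal O_Y[\varepsilon]/(\varepsilon^N)$ with connection $d+\varepsilon\,d\log g$. Give it the rational structure $g^{-\varepsilon}\,\mathbf Q[2\pi i\varepsilon]$, and the filtrations for which $\varepsilon^j$ has type $(-j,-j)$. This is the pullback under $g$ of the $(N-1)$st symmetric power of the Kummer variation, hence a variation. Its canonical extension is $\mathcal O_{\overline Y}[\varepsilon]/(\varepsilon^N)$.

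By (B4), $V_N=\mathbb H^n(E^\bullet/\varepsilon^NE^\bullet)$ is a variation, and the projections and multiplication by $\varepsilon$ induce morphisms. There are exact sequences
$$
0\to H/\varepsilon^NH\to V_N\to\ker(\varepsilon^N|H^{n+1})\to0 .
$$
The map $V_{N+c}\to V_N$ induces multiplication by $\varepsilon^c$ on the last terms. This is zero for large $c$, since $H^{n+1}$ is noetherian. Hence $H/\varepsilon^NH$ is the image of $V_{N+c}\to V_N$. It is therefore a variation, and (E2) holds.

By strictness, its $F^p$ is the image of $F^pV_{N+c}$. When $N+c>n-p$, the complex $F^pE^\bullet$ maps isomorphically onto $F^p(E^\bullet/\varepsilon^{N+c}E^\bullet)$. So (B4) gives (E1). Finally $H/\varepsilon H$ is a subvariation of $V_1$, whose fibres are $H^n(Y_s)$. This gives (E3). ∎

**Lemma 7.** *Let $P$ be an $\varepsilon$-variation and $P_{\rm tor}$ its $\mathcal O[\varepsilon]$-torsion. Then $P_{\rm tor}$ is killed by a nonzero element of $\mathbf C[\varepsilon]$, and $P/P_{\rm tor}$ is an $\varepsilon$-variation.*

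*Proof.* The connection preserves $P_{\rm tor}$. So its annihilator is a nonzero ideal of $\mathcal O[\varepsilon]$, stable under the derivations of $\mathcal O$. The leading coefficients of its elements of least degree form, together with $0$, a nonzero ideal of $\mathcal O$ stable under derivations. As $S$ is smooth and connected, this ideal is $\mathcal O$. Thus the annihilator contains a monic element of least degree. Its derivatives have smaller degree and vanish, so it lies in $\mathbf C[\varepsilon]$.

It follows that $P_{\rm tor}$ is the sum of a part killed by some $\varepsilon^c$ and a part on which $\varepsilon$ is invertible. Hence the kernel of the morphism $\varepsilon^c:P_N(c)\to P_{N+c}$ is $(P_{\rm tor}+\varepsilon^NP)/\varepsilon^NP$. So $(P/P_{\rm tor})_N$ is a quotient variation of $P_N$, and (E1)–(E3) pass to it. ∎

**Proposition 8.** *Let $P$ be a torsion-free $\varepsilon$-variation. For $0\le k\le n$, choose an $\mathcal O$-submodule $G^k\subset F^kP$ mapping isomorphically onto the projective module $\operatorname{Gr}_F^kP_1$. Then*
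$$
P=\bigoplus_kG^k[\varepsilon],\qquad F^pP=\bigoplus_k\ \bigoplus_{0\le j\le k-p}\varepsilon^jG^k,\tag{4}
$$
$$
\nabla_SF^pP\subset F^{p-1}P\otimes\Omega^1_S.\tag{5}
$$
*In particular $F^pP\to F^pP_N$ is bijective for $N>n-p$.*

*Proof.* Since $P$ is torsion-free, the sequences $0\to P_N(1)\to P_{N+1}\to P_1\to0$ are exact. By strictness, so are
$$
0\to F^{p+1}P_N\xrightarrow{\ \varepsilon\ }F^pP_{N+1}\to F^pP_1\to0 .
$$
Induction on $N$ gives
$$
F^pP_N=\bigoplus_k\ \bigoplus_{0\le j\le k-p,\ j<N}\varepsilon^jG^k.\tag{6}
$$
Thus the second sum in (4) is direct, and it lies in $F^pP$.

Let $v\in F^pP$ and $N>n-p$. By (6), exactly one element $v'$ of that sum is congruent to $v$ modulo $\varepsilon^N$. By uniqueness, $v'$ does not depend on $N$. So $v-v'\in\bigcap_N\varepsilon^NP$, which is zero by Krull's theorem. This proves the second formula of (4). The first follows because $F$ is exhaustive.

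Griffiths transversality holds in every $P_N$. Comparing coefficients by means of (4) and (6) gives (5). ∎

The group $\mu_\ell$ acts on all these objects. From now on, $P$ denotes the part of $H/H_{\rm tor}$ on which it acts by primitive characters. This part is cut out by an idempotent of $\mathbf Q[\mu_\ell]$, so it is a torsion-free $\varepsilon$-variation. Let $M\subset P$ be the eigenspace for the character by which $\mu_\ell$ acts on $y$. Choosing the $G^k$ stable under $\mu_\ell$, we have (4) and (5) for $M$.

The local system $P_N$ is the sum of the Galois conjugates of $M_N$, compatibly with $W$. Hence unipotence of monodromy, and finiteness of monodromy on $W_q/W_{q-2}$, can be tested on either of them.

The residues of $d+\varepsilon\,d\log g$ along $D$ lie in $\mathbf Z\varepsilon$, so none is a positive integer in $K(\varepsilon)$. By [13, II.3.13–3.14], the logarithmic complex computes the twisted cohomology of $Y$ over $K(\varepsilon)$. Multiplication by $y$ identifies $(\Omega^\bullet,\nabla)$ with the relevant eigenspace of the de Rham complex of $Y$. Therefore
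$$
M\otimes_{\mathcal O[\varepsilon]}K(\varepsilon)=\mathcal H .\tag{7}
$$

## 5. Proof of Theorems 1 and 2

**Proof of Theorem 1.** On a Zariski neighbourhood of $s_0$, the modules $G^k$ belonging to $M$ are free. Let $e$ be the union of their bases, with $e_i\in G^{k_i}$. By (4) and (7), $e$ is a basis of $\mathcal H$. By (5), $\nabla_Se_j\in F^{k_j-1}M\otimes\Omega_S^1$. By (4), this is the assertion (3). ∎

The next lemma produces all our $\varepsilon$-forms. Its proof uses only (4) and (5).

Put $N=n+2$. Let $\overline Z$ be a complex manifold, $Z$ the complement of a possibly empty normal crossing divisor, and $Z\to S$ a local isomorphism. Assume that the pullback of $M_N$ has unipotent local monodromy, and that $F$ extends to subbundles of the canonical extension $\widetilde M_N$. A tilde denotes canonical extension, which is an exact functor.

**Lemma 9.** *Let $\Lambda\subset M_N|_Z$ be a flat subbundle with $\varepsilon\Lambda\subset\Lambda$. Suppose that*

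- *(a) $\widetilde M_N=F^{1-j}\oplus\varepsilon^j\widetilde\Lambda$ on $\overline Z$, for $j=0,1,2$;*
- *(b) $\Lambda/\varepsilon\Lambda$ has trivial monodromy.*

*Then a flat basis of $\Lambda/\varepsilon\Lambda$ lifts uniquely to a frame $u$ of $F^0\cap\widetilde\Lambda$ on $\overline Z$. Regarded in $F^0M\cong F^0M_N$, it satisfies $\nabla_Su=\varepsilon uA$, with $A$ closed and logarithmic on $\overline Z$. Moreover $u=eT$, where $\deg_\varepsilon T_{ij}\le k_i$ and $\det T=c\,\varepsilon^{\sum k_i}$. The function $c$ has no zero on the part of $Z$ where $e$ is a frame.*

*Proof.* For $j=0,1$ put $U_j=F^{-j}\cap\varepsilon^j\widetilde\Lambda$. Condition (a) gives
$$
\operatorname{Gr}_F^{-j}\widetilde M_N\ \cong\ U_j\ \cong\ \varepsilon^j\widetilde\Lambda/\varepsilon^{j+1}\widetilde\Lambda .
$$
By the first isomorphism and (4), both $U_j$ have rank $r$. By the second, $\varepsilon:U_0\to U_1$ is surjective, hence bijective. The second isomorphism also gives the frame $u$.

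The logarithmic form $\nabla_Su_i$ has values in $F^{-1}$ by (5). It has values in $\varepsilon\widetilde\Lambda$ because $u_i$ is flat modulo $\varepsilon\Lambda$. So it has values in $U_1=\varepsilon U_0$. This gives $\nabla_Su=\varepsilon uA$ in $F^{-1}M_N$, with $A$ logarithmic. Since $F^{-1}M\cong F^{-1}M_N$, the identity holds in $M$ itself.

The degree bound for $T$ is (4). As $u$ induces a frame of $\operatorname{Gr}^0_F$, the polynomial $\det T$ has degree exactly $\kappa=\sum k_i$ at each point. On the other hand, the $\mathbf C[\varepsilon]$-span of $u$ in a fibre of $M_N$ lies in $\Lambda$, whose codimension is $\operatorname{rank}F^1=\kappa$. So the cokernel of $T$ on $\mathbf C[[\varepsilon]]^r$ has length at least $\kappa$. Hence $\varepsilon^\kappa$ divides $\det T$, and $\det T=c\,\varepsilon^\kappa$.

Thus $u$ is a basis. Integrability reads $\varepsilon\,dA+\varepsilon^2A\wedge A=0$, so $dA=0$. ∎

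We shall take for $\Lambda$ the space $\Lambda_0$ of (B2), formed in $M_N$. The cokernel of $\varepsilon$ on $P_N$ is $P_1$, and $I^{a,b}(P_1)=0$ for $a<0$. Therefore $\varepsilon:I^{a,b}\to I^{a-1,b-1}$ is surjective for $a\le0$, and
$$
\varepsilon^j\Lambda_0=\Lambda_{-j}\qquad(j\ge0).\tag{8}
$$
The same argument proves (8) for limit mixed Hodge structures.

**Proof of Theorem 2.** Take roots of $t_1,\dots,t_\nu$ so that $P_1$ has unipotent local monodromy. Then so has $P_N$, which is a successive extension of copies of $P_1$.

On a polydisc $\overline Z$ about $o$, identify $\widetilde M_N$ with the constant bundle with fibre $\widetilde M_N(o)$, in such a way that
$$
\nabla_S=d+\sum R_i\,\frac{dt_i}{t_i}
$$
with constant nilpotent $R_i$. Then $\varepsilon$ acts by a constant matrix. Let $\widetilde\Lambda$ be the constant subbundle whose fibre is the space $\Lambda_0$ of the limit mixed Hodge structure.

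By (B3) and (8), $R_i\Lambda_0\subset\Lambda_{-1}=\varepsilon\Lambda_0$. Hence $\Lambda$ is flat and (b) holds. By (8), condition (a) holds at $o$, and therefore on a smaller polydisc. Lemma 9 now gives $u$. A closed logarithmic form on a polydisc has the shape $\sum A_i\,dt_i/t_i+dB$. The matrix $T$ is meromorphic at $o$ because $M_N$ has regular singularities.

Finally, the flat sections of $M_N$ are spanned by the entries of the rows $\varepsilon^je\Psi^{-1}$ modulo $\varepsilon^N$. Each $u_i$ is the projection of a flat section to $F^0$ along $\varepsilon\Lambda$, and $\varepsilon\Lambda$ is spanned by flat sections. So the coefficients of $T$ are rational in the entries of $\Psi_0,\dots,\Psi_{n+1}$. ∎

Symmetries and other relations among integrals replace $\mathcal H$ by a subquotient. An $\varepsilon$-form still exists.

**Proposition 10.** *Let $\mathcal H'$ be any subquotient of $\mathcal H$, as a $K(\varepsilon)$-space with connection. Then $\mathcal H'$ has a basis satisfying (3) for some integers $k_i\ge0$. It has an $\varepsilon$-form near a general point of $S$.*

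*Proof.* Let $\mathcal O_\infty\subset K(\varepsilon)$ be the local ring at $\varepsilon=\infty$. By (3), the lattice $\bigoplus K[\varepsilon]e_i$ is stable under $\nabla_S$, and the lattice $\bigoplus\mathcal O_\infty\varepsilon^{k_i}e_i$ is stable under $\varepsilon^{-1}\nabla_S$. Intersecting and projecting gives two lattices in $\mathcal H'$ with the same properties.

They define a vector bundle on $\mathbf P^1_K$, which is a sum of line bundles [21]. So the first lattice has a basis $e'_i$ such that the $\varepsilon^{k'_i}e'_i$ are a basis of the second. This gives (3). Adding a constant to all $k'_i$, we may assume $k_i'\ge0$.

Define $F$ by (4), so that (5) holds. Apply Lemma 9 on a small ball, with $n$ replaced by $\max k'_i$. For $\Lambda$ take the parallel transport of $\bigoplus\varepsilon^{k'_i}\mathbf C[\varepsilon]e'_i$ from the centre. Condition (a) holds at the centre, hence nearby, and (b) is automatic. ∎

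## 6. Case of Polylogarithms

We say that a variation $V$ has *property* (L) if every $W_qV/W_{q-2}V$ has finite monodromy. The property passes to subquotients, direct sums and Tate twists. If $Z\to S$ is étale, the image of $\pi_1(Z)$ has finite index, so (L) can be tested on $Z$.

**Proof of Theorem 3.** Put $N=n+2$.

*(2) ⇒ (1).* In a basis in $d\log$ form, Picard iteration gives a fundamental solution whose Taylor coefficients are $d\log$ integrals. The Laurent coefficients of the change of basis are algebraic functions.

*(1) ⇒ (3).* Choose one connected $Z$, étale over $S$, on which all entries of $\Psi_0,\dots,\Psi_{N-1}$ are expressed as in Definition 4. Continue these expressions along a loop and evaluate at the base point. This shows that the matrix coefficients of $\pi_1(Z)$ on the dual of $M_N$ are $d\log$ integrals.

By Lemma 3 the monodromy of $M_N$, and hence of $P_N$, is unipotent. By semisimplicity it is trivial on $\operatorname{Gr}^W$. On $W_qM_N/W_{q-2}M_N$ it therefore has the form $1+c(\gamma)$, where
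$$
c:\pi_1(Z)\to\operatorname{Hom}(\operatorname{Gr}^W_q,\operatorname{Gr}^W_{q-1})
$$
is a homomorphism. By the last assertion of (B3), $c$ vanishes on loops around boundary divisors. Its entries are $d\log$ integrals, so $c=0$ by Lemma 3.

*(3) ⇒ (2).* Choose a connected finite étale covering $S'\to S$ on which all $W_qP_N/W_{q-2}P_N$ have trivial monodromy. By (B1) they are constant variations. In particular $P_N$ is unipotent on $S'$. Let $\overline{S'}$ be a smooth projective compactification with normal crossing boundary.

*Step 1. The spaces $\Lambda_p$ form flat subbundles, and $\Lambda_p/\Lambda_{p-1}$ has trivial monodromy.*

By Lemma 2, it suffices to prove this for the holomorphic subbundles $C_p$. Take a constant section of $F^{q-p}(W_q/W_{q-2})$, and a local holomorphic lift $v$ to $F^{q-p}\cap W_q$. By transversality,
$$
\nabla_Sv\in(F^{q-p-1}\cap W_{q-2})\otimes\Omega^1\subset C_{p-1}\otimes\Omega^1 .
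$$
Two lifts differ by a section of $F^{q-p}\cap W_{q-2}\subset C_{p-1}$. By induction on $q$, such lifts generate $C_p$. Hence $C_p$ is flat, and $C_p/C_{p-1}$ is generated by global flat sections.

*Step 2. There is an algebraic $\varepsilon$-form with logarithmic poles.*

The canonical extension of $\operatorname{Gr}^W_q$ is a constant bundle. By (B3) and continuity, $F^{p+1}$ induces on it the constant sum of the Hodge components of type $(a,q-a)$ with $a>p$. The bundle $\widetilde\Lambda_p$ induces the sum of the other components. By induction on $q$ and a count of ranks,
$$
\widetilde P_N=F^{p+1}\oplus\widetilde\Lambda_p\quad\text{on all of }\overline{S'} .
$$
By (8) and Step 1, Lemma 9 applies to $\Lambda=\Lambda_0\cap M_N$ on $\overline{S'}$. It gives $\nabla_Su=\varepsilon uA$, where the entries of $A$ are global logarithmic forms. The sections $u_i$ are algebraic by GAGA. The formula for $\det T$ shows that they are a basis over $\mathcal O(S')[\varepsilon^{\pm1}]$.

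*Step 3. The entries of $A$ are combinations of forms $d\log h$.*

Let $\mathfrak b$ be the image of $\mathfrak a\subset\mathbf Q\pi_1(S')$ in the endomorphisms of a fibre of $P_N$. By (B5) it is a mixed Hodge substructure. By the choice of $S'$ it lies in $W_{-2}$. Dualizing the surjective morphism $H_1(S',\mathbf Q)\to\mathfrak b/\mathfrak b^2$, we get a substructure $H'\subset H^1(S',\mathbf Q)$ whose weights are at least $2$. So $H'$ is pure of type $(1,1)$, and it lies in $F^1$.

Recall that global logarithmic $1$-forms map isomorphically onto $F^1H^1(S',\mathbf C)$ [14]. Hence $H'_{\mathbf C}$ is spanned by logarithmic forms $\omega$ with periods in $2\pi i\mathbf Z$. For each of them, $h=\exp\int\omega$ is meromorphic on $\overline{S'}$. So $h\in\mathcal O(S')^\times$ and $\omega=d\log h$.

The sections $u(1-\varepsilon\int A)$ are flat in $\Lambda/\varepsilon^2\Lambda$. Thus $\gamma\mapsto\int_\gamma A_{ij}$ is a matrix coefficient of $P_N$. Being a homomorphism, it kills $\mathfrak a^2$, and so it defines a linear form on $\mathfrak b/\mathfrak b^2$. Therefore $A_{ij}\in H'_{\mathbf C}$. ∎

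**Remark.** The proof of (1) ⇒ (3) uses only $\Psi_0,\dots,\Psi_{n+1}$. So if these $n+2$ coefficients are polylogarithmic, all the others are. The proof of (3) ⇒ (2) applies to any torsion-free $\varepsilon$-variation with $\mu_\ell$-action whose truncation of order $n+2$ has property (L).

For a variation $V$, let $V^\flat$ be the smallest subvariation such that $V/V^\flat$ has (L). It exists because $V/(V_1\cap V_2)$ embeds in $V/V_1\oplus V/V_2$. Since (L) passes to subobjects, a morphism $V\to V'$ maps $V^\flat$ into $V'^\flat$. Since (L) passes to quotients, a surjection maps $V^\flat$ onto $V'^\flat$.

The formation of $V^\flat$ commutes with pullback to a finite étale Galois covering $Z$ of a dense open subset of $S$. Indeed $(V|_Z)^\flat$ is Galois invariant. So it descends, and by (B1) it extends to a subvariation of $V$ whose quotient has (L).

**Lemma 11.** *Let $v$ be a local flat linear form on a variation $V$. Suppose that its values on algebraic sections are functions of the kind described in Theorem 4. Then $v$ vanishes on $V^\flat$.*

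*Proof.* Logarithms and multiple polylogarithms are periods of unipotent Hodge–Tate variations ([18], [30]). That is, they are values of flat linear forms on algebraic sections. Use pullbacks, sums and tensor products, and replace $S$ by a suitable $Z$ as above. We obtain one nonzero unipotent Hodge–Tate variation $\mathbb T$ such that the values of $v$ are sums of periods of $\mathbb T$.

By analytic continuation along loops, each function $\gamma\mapsto v(\gamma x)$, for $x$ in a fibre of $V$, is a matrix coefficient of $\mathbb T$. Let $\mathfrak n\subset\mathbf Q\pi_1$ be the annihilator of $\mathbb T$. Then $v$ kills $\mathfrak nV$. Also $\mathfrak a^k\subset\mathfrak n\subset\mathfrak a$ for some $k$.

The subsystem $\mathfrak aV$ is the annihilator of the invariants of the dual of $V$. It is a subvariation by (B1), and by iteration so is $\mathfrak a^kV$. By (B5), $\mathfrak n/\mathfrak a^k$ is the kernel of the morphism $\Pi_k\to\operatorname{End}\mathbb T$. So $\mathfrak nV/\mathfrak a^kV$ is the image of a morphism, and $\mathfrak nV$ is a subvariation.

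Since $\mathbb T$ is unipotent and has only even weights, $\mathfrak a/\mathfrak n$ embeds in $W_{-2}\operatorname{End}\mathbb T$. Thus $\mathfrak a/\mathfrak n$ has weights at most $-2$. Its action on $V/\mathfrak nV$ is a morphism, and so maps $W_q$ into $W_{q-2}$. Hence $V/\mathfrak nV$ has (L), and $V^\flat\subset\mathfrak nV$. ∎

**Proof of Theorem 4.** Put
$$
P^\flat=\{w\in P:\ w\bmod\varepsilon^N\in(P_N)^\flat\ \text{for all }N\}.
$$
By functoriality this is an $\mathcal O[\varepsilon]$-submodule, stable under $\nabla_S$ and $\mu_\ell$.

It maps onto every $(P_N)^\flat$. Indeed, the maps $F^p(P_{N+1})^\flat\to F^p(P_N)^\flat$ are surjective by strictness. By the last assertion of Proposition 8, a compatible sequence of lifts comes from a single element of $F^pP$.

Hence $P/P^\flat$ is an $\varepsilon$-variation with truncations $P_N/(P_N)^\flat$. Let $P'$ be its quotient by torsion. By Lemma 7, $P'$ is a torsion-free $\varepsilon$-variation, and all $P'_N$ have (L). By the Remark above, the quotient of $\mathcal H$ defined by $P'$ has a basis in $d\log$ form.

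It remains to see that $\mathcal J$ factors through $P'$. Multiply $\mathcal J$ by a power of $\varepsilon$, so that $\mathcal J(M)\subset\mathcal M[[\varepsilon]]$. Extend it by zero on the other eigenspaces of $P$. For $j<N$, the coefficient of $\varepsilon^j$ in $\mathcal J$ is a flat linear form on $P_N$, to which Lemma 11 applies. So $\mathcal J$ kills $P^\flat$. It also kills the torsion of $P/P^\flat$, since its target is torsion-free. ∎

## 7. Hypersphere Arrangements and an Example

**Theorem 5.** *Suppose that $H^n(Y_s,\mathbf Q)$ is Hodge–Tate for one $s\in S$. Then $\mathcal H$ has a basis in $d\log$ form, with the entries of the $A_\nu$ in $\mathbf Q(\mu_\ell)$.*

*In particular, let $a_j\in\mathbf Z$, and let every $f_j$ be a multiple of a common quadratic form $Q(x)$ plus an affine function. Then a $d\log$ form with rational $A_\nu$ exists. This covers every family of arrangements of hyperspheres and hyperplanes, whichever Cayley–Menger determinants vanish on it.*

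*Proof.* The variation $P_1$ is Hodge–Tate, and hence so is every $P_N$. The monodromy of $\operatorname{Gr}^WP_1$ preserves a lattice and a definite form, so it is finite. On a finite covering $P_N$ is therefore unipotent, and $\operatorname{Gr}^WP_N$ is trivial by semisimplicity. As only even weights occur, condition (3) of Theorem 3 holds.

In the proof of that theorem we now have $\varepsilon^j\Lambda=W_{-2j}M_N$. Choose the flat basis of $\operatorname{Gr}^W_0M_N$ rational over $\mathbf Q(\mu_\ell)$. Then $2\pi i\varepsilon u$ gives a rational basis of $\operatorname{Gr}^W_{-2}M_N$. The monodromy on $W_0/W_{-4}$ shows that the periods of $A/2\pi i$ lie in $\mathbf Q(\mu_\ell)$. Take the $h_\nu$ multiplicatively independent modulo constants. Then the classes $d\log h_\nu/2\pi i$ are rational and linearly independent, so the $A_\nu$ have entries in $\mathbf Q(\mu_\ell)$.

For the second assertion take $\ell=1$, so that $Y=X$. Every intersection of the hypersurfaces $f_j=0$ is cut out of an affine subspace by at most one equation of degree two. So it is empty, an affine space, or a difference of two projective quadrics. Projective quadrics, singular or not, are paved by affine spaces. Hence each intersection has Hodge–Tate cohomology with compact supports. By Mayer–Vietoris the same is true of the union of the hypersurfaces, and then of its complement $X_s$. Poincaré duality finishes the proof. ∎

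**Example.** The following case of Theorem 2 is of the type treated in [1]. Take
$$
\Phi=x^{-1/2+\varepsilon}(1-x)^{-1/2-\varepsilon}(1-sx)^{-1/2-\varepsilon},
$$
and let $\vartheta$ be covariant differentiation along $s\,d/ds$. With $e_1=dx$ and $e_2=\vartheta e_1$, Gauss' equation reads
$$
\vartheta e_2=\frac{s}{1-s}\Big((\tfrac12+\varepsilon)^2e_1+(1+2\varepsilon)e_2\Big).
$$
This is (3) with $(k_1,k_2)=(1,0)$. Put $\psi={}_2F_1(\frac12,\frac12;1;s)$ and
$$
u_1=\varepsilon\,\frac{e_1}{\psi},\qquad u_2=\psi^2\big((1-s)\vartheta-\varepsilon s\big)\frac{e_1}{\psi}.
$$
Then
$$
\nabla_Su=\varepsilon\,u\begin{pmatrix}s\psi^2&s\psi^4\\1&s\psi^2\end{pmatrix}\frac{ds}{s(1-s)\psi^2},
$$
which has a simple pole at $s=0$. Here $M_1$ is the first cohomology of the Legendre family, which is pure with infinite monodromy. By Theorem 3 no $d\log$ form exists.
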